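\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prbm}{Problem}
\numberwithin{equation}{section}

\title{Factoring birational maps without flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that finitely many birational $\bQ$-factorial projective klt
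pairs, of any dimension, have a common log resolution from which each
of them is reached by a log minimal model program consisting of
divisorial contractions only.
\end{abstract}

\maketitle

\section{Introduction}

A $\bQ$-factorial klt pair can be recovered from any of its log
resolutions by a log minimal model program (cf.\ \cite{BCHM}). Such a
program usually passes through flips. The question whether a better
choice of resolution avoids them arises in two ways.

\begin{enumerate}
\item {\it Resolution by divisorial contractions.} Extending work of
Hayakawa \cite{Hay}, J.~A.~Chen resolved terminal threefolds by
sequences of divisorial contractions \cite{Ch}. Related
factorizations of threefold flips and flops are due to Chen and Hacon
\cite{CH} and to H.-K.~Chen \cite{HKC}. These results rest on the
classification of terminal threefold singularities, which has no
counterpart in higher dimensions.

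\item {\it Strong factorization.} Two birational smooth projective
varieties are conjectured to have a common iterated blowup along
smooth centers (cf.\ \cite{AKMW}). This was recently proved for
threefolds \cite{O3}. Allowing weighted blowups, Adiprasito and Pak
proved it for toric varieties of all dimensions \cite{AP}.
\end{enumerate}

We solve both problems, in every dimension, in the category of the
log minimal model program. By a {\it divisorial contraction} we mean
a projective birational morphism of normal $\bQ$-factorial varieties
with exactly one exceptional prime divisor.

\begin{thm}\label{main}
Consider finitely many projective $\bQ$-factorial klt pairs with the
same function field. They have a common projective log resolution $W$
with the following property. For each $(X,\Delta)$ among them, there
is a sequence of klt pairs
$$(W,\Delta_m)=(X_m,\Delta_m)\to\cdots\to(X_0,\Delta_0)=(X,\Delta)$$
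in which $X_i\to X_{i-1}$ is a $(K_{X_i}+\Delta_i)$-negative
divisorial contraction and $\Delta_{i-1}$ is the push-forward of
$\Delta_i$.
\end{thm}

To our knowledge this is new even for a single variety. It follows
from a more precise statement, in which the whole exceptional divisor
stays log canonical.

\begin{thm}\label{lc}
Consider finitely many projective lc pairs with the same function
field, whose underlying varieties are $\bQ$-factorial and klt. They
have a common projective log resolution $W$ such that, for each
$(X,\Delta)$ among them, $W\to X$ is a composition of divisorial
contractions $W=X_m\to\cdots\to X_0=X$ and for every $i$
\begin{enumerate}
\item $X_i$ is klt;
\item $X_i$, with the strict transform of $\Delta$ plus the reduced
exceptional divisor of $X_i\to X$, is an lc pair.
\end{enumerate}
\end{thm}

\begin{cor}
Every birational map of projective $\bQ$-factorial klt varieties, in
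particular every flip or flop between them, can be written as
$$X=X_0\leftarrow X_1\leftarrow\cdots\leftarrow W\to\cdots\to
X'_1\to X'_0=X',$$
where $W$ is smooth, all the varieties are klt, and all the arrows
are divisorial contractions.
\end{cor}

The intermediate varieties need not be smooth or terminal. Thus we do
not prove strong factorization with smooth centers, nor the terminal
form of (1); see Section 4.

Here is the idea of the proof. Fix a transcendence basis
$y_1,\dots,y_n$ of the function field. By induction on $k$, we extract
divisors until the variety maps to a toroidal model of
$\bC(y_1,\dots,y_k)$, up to a finite group, with log canonical fibers
in a suitable sense. For $k=n$ this forces it to be toroidal, and
\cite{AP} applies. To pass from $k$ to $k+1$, we measure the worst
fiber of $y_{k+1}$ by a threshold $t\le1$. Finitely many extractions
increase $t$, and the ascending chain condition (ACC) brings it to $1$.

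Several ingredients come from elsewhere. Induction through families
of pointed curves is the method of \cite{AdJ,BP}. The use of ACC to
stop a sequence of extractions goes back to the Sarkisov program
\cite{Co}; see \cite{Has} for that program in all dimensions. The
number $t$ is a relative version of the interpolated threshold of a
foliation, an idea of McKernan (cf.\ \cite{Fol}).

Section 2 develops the operations on towers of divisorial
contractions. Section 3 carries out the induction and proves the
theorems. We work over $\bC$, and boundaries have rational
coefficients.

\section{Preliminaries}

\subsection{Log discrepancies and quoted results}
A {\it valuation} is a positive rational multiple of a divisorial
valuation. We write $F$ also for $\ord_F$. The log discrepancy
$A_{X,\Gamma}(v)$ is homogeneous in $v$, and its zeros are the
{\it lc places}. A function of valuations of a field is evaluated on
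valuations of a larger field by restriction, with value $0$ when the
restriction is trivial. If $h$ is generically finite and
$K_{X'}+\Gamma'=h^*(K_X+\Gamma)+R$, then
$A_{X,\Gamma}(v)=A_{X',\Gamma'}(v)+v(R)$.

Toroidal pairs have no self-intersections \cite{KKMS}. A toroidal
(that is, dominant log smooth) morphism $(W,D_W)\to(Y,\Sigma)$
satisfies
\begin{equation}\label{tor}
A_{W,D_W}\ge A_{Y,\Sigma}.
\end{equation}
Indeed, the log discrepancy is the order of a local generator of the
log canonical sheaf, viewed as a form with log poles along $v$. A
generator on $W$ is the wedge of a generator on $Y$ with logarithmic
$1$-forms.

We use the following known results.

\begin{enumerate}
\item[(Q1)] An exceptional divisor of log discrepancy at most $1$
over a $\bQ$-factorial klt pair is the exceptional divisor of a
divisorial contraction \cite[Corollary 1.4.3]{BCHM}.

\item[(Q2)] Fix the dimension, and a DCC set containing the
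coefficients of the effective $\bQ$-Cartier divisors $\Gamma$ and
$B$, where $(X,\Gamma)$ is lc. The numbers $\lct(X,\Gamma;B)$ satisfy
ACC \cite[Theorem 1.1]{HMX14}. So do the numbers $c$ such that
$\lct(X,(1-\delta)\Gamma;B)=c\delta$ for all small $\delta\ge0$
\cite[Theorem 1.2]{HLQ}.

\item[(Q3)] An lc pair has finitely many lc centers, and their
intersections are unions of lc centers \cite[Theorem 9.1]{Fu}. A pair
is lc near a component $F$ of coefficient one if and only if the
normalization of $F$, with the different, is lc \cite{Ka}.

\item[(Q4)] Let $W\to U$ be projective with connected fibers, $U$ a
smooth affine variety, and $(W,\Phi)$ a klt pair which is snc over
$U$. For $m\Phi$ integral, $h^0(W_u,m(K_{W_u}+\Phi_u))$ is
independent of $u$, and all these sections extend to $W$
\cite[Theorem 4.2]{HMX18}.

\item[(Q5)] A dominant morphism $X\to Y$ of projective varieties
becomes a toroidal morphism of snc pairs $(W,D_W)\to(Y_1,\Sigma_1)$
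after projective modifications. The divisor $D_W$ may be assumed to
contain the exceptional locus of $W\to X$ and the preimage of a given
proper closed subset \cite{AK}, \cite[Theorem 1.1]{ADK}. The morphism
stays toroidal after normalized base change (main components) to a
toroidal pair dominating $Y_1$ whose boundary contains the preimage
of $\Sigma_1$.
\end{enumerate}

\subsection{Towers}
We need to allow finite covers and to treat several varieties at
once.

\begin{defn}
A {\it model} is a projective lc pair $(X,D)$ of pure dimension $n$,
possibly disconnected, with an action of a finite group $G$, such
that $D$ is reduced and invariant, $G$ acts freely outside $D$, and
$X/G$ is $\bQ$-factorial and klt.

A {\it tower} is a finite composition of equivariant birational
morphisms of models $(X',D')\to(X,D)$, where $X'/G\to X/G$ is an
isomorphism or a divisorial contraction, and $D'$ contains the
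exceptional divisors and the strict transform of $D$.
\end{defn}

On a model, invariant divisors are $\bQ$-Cartier, the quotient map
$(X,D)\to(X/G,D/G)$ is crepant, and $X$ is klt.

Let $\Gamma\ge D$ be invariant with $(X,\Gamma)$ lc. Applying (Q1) to
$(X/G,(1-\delta)\Gamma/G)$ and normalizing, we can extract the orbit
of any exceptional lc place. A {\it crepant tower} for $\Gamma$ is a
sequence of such extractions, where $\Gamma'$ is the crepant pull-back
and $D'=\lfloor\Gamma'\rfloor$.

\begin{lem}\label{sep}
Let $B$ be an effective divisor having no common component with
$\lfloor\Gamma\rfloor$. There is a crepant tower for $\Gamma$ on which
the strict transform of $B$ contains no lc center.
\end{lem}

\begin{proof}
Passing to a component of the quotient, assume that $G$ is trivial
and $X$ is irreducible. Suppose that $B$ contains an lc center, and put
$$c=\min\{v(\Gamma)/v(B) : v\text{ an lc place},\ v(B)>0\}.$$
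A log resolution shows that the minimum exists and that
$\lct(X,(1-\delta)\Gamma;B)=c\delta$ for small $\delta$. It is
positive, since $v(\Gamma)=A_{X,0}(v)$ for lc places. By (Q2), it is
enough to increase $c$ by a crepant tower.

The function $\lambda(v)=v(\Gamma)-c\,v(B)$ is nonnegative on lc
places. Take an lc place $E$ with $\lambda(E)=0$. It is exceptional,
as $\ord_E(B)>0$. Extract it by $\pi:X'\to X$. Then
$\Gamma'-cB'=\pi^*(\Gamma-cB)+E$, so with the same $c$ we have
$\lambda'(v)=\lambda(v)+v(E)$. Now $\pi$ is an isomorphism outside
$E=\pi^{-1}\pi(E)$. Hence the finite set of centers of lc places with
$\lambda=0$ loses the element $\pi(E)$ and gains none. After finitely
many steps it is empty, and $c$ has increased.
\end{proof}

A {\it $\bQ$-ideal} $\fb$ is a formal nonnegative rational power
$\fb_0^s$ of an ideal which is nonzero on each component. A
{\it general divisor} of $\fb$ is $s/m$ times the sum of the divisors
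of $m\gg0$ general sections of a sufficiently ample twist of $\fb_0$.
For invariant $\fb$, its {\it transform} on a tower $(X',D')$ is the
$\bQ$-ideal $\fb'$ with
$$v(\fb')=v(\fb)-v\Big(\sum_{F\subset D'}\ord_F(\fb)F\Big).$$
Thus $0\le v(\fb')\le v(\fb)$, and taking transforms is transitive.

\begin{cor}\label{sepcor}
Each of the following is achieved by a crepant tower.
\begin{enumerate}
\item For a given invariant $\bQ$-ideal $\fb$, every lc place has
$v(\fb')=0$.
\item A given rational map to a projective scheme is defined at the
generic point of every lc center.
\item A given rational function whose divisor is supported on $D$ is
a morphism to $\bP^1$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1) and (2), take a general member $B$ of the relevant linear
system. On a log resolution its free part contains no lc center. So
on every crepant tower, the strict transform of its part outside
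$\lfloor\Gamma\rfloor$ is a member of the transformed system, and
Lemma \ref{sep} applies. In (3), the indeterminacy locus is the
intersection of the zero and polar divisors. It is a union of lc
centers by (Q3), so it is empty once (2) holds.
\end{proof}

\begin{cor}\label{raise}
Let $G$ be trivial and $B$ a prime divisor. By crepant towers and
increases of the boundary, always through lc pairs, we can make the
coefficient of the strict transform of $B$ equal to $1$.
\end{cor}

\begin{proof}
Raise the coefficient to the lc threshold. If it is less than $1$,
apply Lemma \ref{sep}; then it can be raised again. This stops by (Q2).
\end{proof}

\subsection{Changing the base}
A {\it base} is an irreducible projective toroidal pair $(Y,\Sigma)$
with a faithful action of $G$. A model {\it over} it has an equivariant
morphism $f:X\to Y$, dominant on each component, with
$f^{-1}(\Sigma)\subset D$. Put
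$$a(v)=A_{X,D}(v)-A_{Y,\Sigma}(v).$$

\begin{defn}
Let $\fa$ be an invariant $\bQ$-ideal. We say that $(X,D,\fa)$ is
{\it lc over $Y$} if $a(v)\ge v(\fa)$ for all $v$. A valuation giving
equality is a {\it relative lc place}. We omit $\fa$ if it is trivial.
\end{defn}

In this situation every lc place of $(X,D,\fa)$, in particular every
component of $D$, is a relative lc place with $A_{Y,\Sigma}=0$. A
crepant tower for $(X,D,\fa)$ means one for $D+\Theta$, where $\Theta$
is the $G$-average of a general divisor of $\fa$. This pair is lc and
has the same lc places as $(X,D,\fa)$.

We allow three kinds of {\it base change} $(Y',\Sigma')\to(Y,\Sigma)$.
\begin{enumerate}
\item[(B1)] For $(Y,\Sigma)$ snc, the blowup of a smooth center having
normal crossings with $\Sigma$, whose components form one orbit. The
center may be a divisor, and $\Sigma'$ is the preimage of its union
with $\Sigma$.
\item[(B2)] The normalized blowup of an invariant monomial ideal.
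\item[(B3)] For $(Y,\Sigma)$ snc, a finite cover, \'etale outside
$\Sigma$ and Galois over $Y/G$. The group is replaced by this Galois
group.
\end{enumerate}
By equivariant toroidal resolution and functorial principalization
\cite{KKMS,Ko}, steps (B1) and (B2) lead to an snc base which
dominates any given modification of $Y$, and whose boundary contains
the preimage of any given proper closed subset.

In case (B3) we replace $X$ by its normalized pull-back. This changes
neither $X/G$ nor the function $a$. In the other cases we use the
following lemma.

\begin{lem}\label{follow}
Let $(X,D,\fa)$ be lc over $Y$, and let $Y'\to Y$ be of type {\rm(B1)}
or {\rm(B2)}. There is a tower $(X',D')$ which is a model over $Y'$
and satisfies $a'(v)-v(\fa')=a(v)-v(\fa)$ for all $v$.
\end{lem}

\begin{proof}
Let $I$ be the ideal blown up. In case (B1) let $r$ be the codimension
of the center minus the number of components of $\Sigma$ containing
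one of its components. In case (B2) let $r=0$. Then
$A_{Y',\Sigma'}(v)=A_{Y,\Sigma}(v)-r\,v(I)$, so $(X,D,\fc)$ is lc for
$\fc=\fa\cdot(I\cO_X)^r$. Take a crepant tower for it such that
$X'\dashrightarrow Y'$ is defined at the generic points of the lc
centers.

The divisor $M=\sum\ord_F(I)F$ on $X'$ is supported on $D'$. For $r=0$
it lies over $\Sigma$. For $r\ge1$, a nonexceptional component $F$
has $1\ge A_{X,D}(F)\ge\ord_F(\fc)\ge1$, so it is an lc place. Hence
$$A_{X',D'}(v)-v(\fa')=A_{X,D}(v)-v(\fa)-r\,v(M).$$
It remains to show that $I\cO_{X'}$ is invertible, for then
$X'\to Y'$ is a morphism and $v(M)=v(I)$.

Let $T$ be the locus where it is not invertible, and suppose $x\in T$.
Near $f(x)$, the ideal $I$ is generated by monomials and by $r$
general sections $h_1,\dots,h_r$ of an ample twist of $I$. Near $x$,
the set $T$ is the intersection of the supports of $\dv(h)-M$, as $h$
runs over these generators. With $\Theta'$ a general divisor of
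$\fa'$, the pair
$$\Big(X',\ D'+\Theta'+\sum_j(\dv(h_j)-M)\Big)$$
is lc, and by (Q3) one of its lc centers lies in $T$. On a log
resolution chosen independently of the $h_j$, this center is the image
of a component of the intersection of $S$ with general members of a
free system, where $S$ is an lc stratum of $(X,D,\fc)$ or a component
of the whole space. By generality $S$ itself maps into $T$. This
contradicts the choice of the tower.
\end{proof}

A {\it move} for $(X,D,\fa)$ is a finite composition of crepant towers
and of base changes accompanied as above. Moves preserve the function
$a(v)-v(\fa)$.

\subsection{Special fibers}
Corollary \ref{sepcor}(1) does not see relative lc places which occur
only in special fibers. We reach them through the invariance of
plurigenera, by an argument modeled on \cite[\S4]{HMX18}.

\begin{prop}\label{rel}
Let $(X,D,\fa)$ be lc over $Y$ and let $\fb$ be an invariant
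$\bQ$-ideal. After a move, $v(\fb')=0$ for every relative lc place $v$.
\end{prop}

\begin{proof}
By (Q5), after steps (B1) and (B2) there are an snc base
$(Y',\Sigma')$ and a log resolution $(W,D_W)$ of $X,D,\fa,\fb$ which is
toroidal over it. Here $W$ need not be equivariant, and $D_W$ contains
the exceptional locus and the preimages of $D$ and of the zero loci of
$\fa,\fb$. Use Lemma \ref{follow} and then Corollary \ref{sepcor}(1) to
obtain $(X',D')$ over $Y'$ such that $\fb'$ has value $0$ at all lc
places of $(X',D',\fa')$. We show that $v(\fb')=0$ for a given
relative lc place $v$.

\smallskip\noindent{\bf Step 1.} {\it The center of $v$.}
For all $w$ we have
\begin{equation}\label{split}
a(w)-w(\fa)=\big(A_{W,D_W}(w)-A_{Y',\Sigma'}(w)\big)+w(R),
\end{equation}
with $R$ supported on $D_W$. The bracket is nonnegative by
\eqref{tor}, and evaluating on the components of $D_W$ gives $R\ge0$.
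In particular the components of $D'$ are toroidal valuations of $W$.

A further step (B2) extracts only lc places of $(X',D',\fa')$, so it
does not alter the values of $\fb'$. After such a step, and toroidal
modifications of $W$, we may assume the following. The center $y$ of
$v$ on $Y'$ lies on at most one component of $\Sigma'$. Its center
$\xi$ on $W$ lies on at most one component of $D_W$. All components of
$D'$ are divisors on $W$, so $W\dashrightarrow X'$ is a birational
contraction.

If $\xi\notin D_W$, then $v(\fb')\le v(\fb)=0$. So let $F$ be the
component through $\xi$. By \eqref{split}, $F$ is an lc place of
$(X',D',\fa')$ and $A_{W,D_W}(v)=A_{Y',\Sigma'}(v)$. The divisor $F$ is
smooth over the open stratum containing $y$, and $\xi$ is a generic
point of its fiber $F_y$. Otherwise, by generic smoothness, there
would be a function $h$ vanishing at $\xi$ with $(W,D_W+\dv h)$ still
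toroidal over $Y'$ near $\xi$, and \eqref{tor} would give
$A_{W,D_W}(v)\ge A_{Y',\Sigma'}(v)+v(h)$. Thus, for a general closed
point $y_0\in\overline{\{y\}}$, the set $\overline{\{\xi\}}$ contains
a connected component of $F_{y_0}$.

\smallskip\noindent{\bf Step 2.} {\it A log smooth family.}
If $y\notin\Sigma'$, let $U\subset Y'\setminus\Sigma'$ be an affine
neighborhood of $u=y_0$, and let $W_U$ be its preimage in $W$.

If $y\in\Sigma'$, choose a smooth complete intersection curve through
$y_0$ which is transversal to $\Sigma'$. Let $U$ be a small affine
neighborhood of the corresponding point $u$ in the space of such
curves. The universal curve is smooth over $Y'$; let $W_U$ be its
fiber product with $W$.

In both cases $W_U\to W$ is smooth, $W_U\to U$ is projective, and the
pull-back of $D_W$ is snc over $U$. The components of $F_{y_0}$ are
divisors in the fiber $W_u$. Over $U$, the divisor $K_{W_U/W}$ is
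linearly equivalent to the pull-back of a nef divisor on $Y'$.

\smallskip\noindent{\bf Step 3.} {\it $X'$ is a canonical model.}
Let $\Gamma'$ be the sum of $D'$ and the transform of a general
divisor of $\fa$. Then $(X',\Gamma')$ is lc, and $K_{X'}+\Gamma'$ is a
pull-back from $X\times Y'$. As $X/G$ is $\bQ$-factorial, there is an
exceptional divisor $\Xi_0\ge0$ with $-\Xi_0$ ample over $X$. Put
$\Xi=\epsilon(\Xi_0+\eta\Gamma')$ with $0<\epsilon\ll\eta\ll1$. Let
$\Lambda$ be the pull-back of a general, sufficiently ample
$\bQ$-divisor on $X\times Y'$ with small coefficients. Then
$\Phi'=\Gamma'-\Xi+\Lambda$ is a klt boundary and $K_{X'}+\Phi'$ is
ample.

Give each prime divisor $E$ on $W$ the coefficient
$\max\{0,1-A_{X',\Phi'}(E)\}$. The resulting klt boundary $\Phi$ is
supported on $D_W$ and on general members of free systems. Shrinking
$U$ around $u$, its pull-back $\Phi_U$ is snc over $U$. On a common
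resolution, with maps $p$ to $W$ and $q$ to $X'$, the negativity lemma
gives
$$p^*(K_W+\Phi)=q^*(K_{X'}+\Phi')+P,$$
where $P\ge0$ is $q$-exceptional. Since $A_{X',\Phi'}(F)=\ord_F(\Xi)<1$,
the divisor $F$ has positive coefficient in $\Phi$ and is not contained
in $p(P)$. The map $W\dashrightarrow X'$ is a morphism outside $p(P)$,
and the stable base locus of $K_{W_U}+\Phi_U$ is the preimage of $p(P)$.

\smallskip\noindent{\bf Step 4.} {\it We have $\xi\notin p(P)$.}
Suppose the contrary. After an \'etale base change of $U$ and passage
to a component, $W_U$ and the components of the preimage of $F$ have
connected fibers. By Step 1, one such component $F_1$ has its fiber
$F_{1,u}$ in the stable base locus. Since sections extend by (Q4), for
small rational $\gamma>0$ and divisible $m$ we get
$$h^0\big(m(K_{W_U}+\Phi_U-\gamma F_1)|_{W_u}\big)
=h^0\big(m(K_{W_U}+\Phi_U)|_{W_u}\big).$$
By (Q4), applied to both boundaries, the equality holds on every
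fiber. So $F_1$ lies in the stable base locus, contrary to Step 3.

Hence $W\to X'$ is a morphism near $\xi$. The pull-back of
$\sum_{E\subset D'}\ord_E(\fb)E$ lies between $0$ and the divisor of
$\fb\cO_W$, so near $\xi$ both are multiples of $F$. Therefore
$v(\fb')=v(F)\ord_F(\fb')=0$.
\end{proof}

\section{Construction of the resolution}

In Subsections 3.1--3.3, $(X,D)$ is a model which is lc over a base
$(Y,\Sigma)$, and $g:X\to\bP^1$ is an invariant morphism such that
$(f,g)$ is dominant on every component. We write $L=\bC(Y)$.

\subsection{Markings}
Put
$$\rho(v)=A_{Y\times\bP^1,\Sigma\times\bP^1}(v)-A_{Y,\Sigma}(v).$$
Base changes do not affect this function.

A {\it marking} is a finite set $Z=\{z_i\}\subset\bP^1(\overline L)$
which contains $0,1,\infty$ and is stable under conjugation over
$L^G$. It is {\it split} if the $z_i$ are morphisms $Y\to\bP^1$, with
distinct values outside $\Sigma$, and the induced map
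$Y\dashrightarrow\overline M_{0,Z}$ is a morphism. Every marking
splits after base changes, and then remains split.

For split $Z$, let $H_i\subset Y\times\bP^1$ be the graph of $z_i$,
and for $i\ne j$ let $\sigma_{ij}$ be the divisor $(z_i=z_j)$ on $Y$.
We use the same symbols for their pull-backs. In a suitable affine
coordinate their local equations are $g-z_i$ and $z_i-z_j$. Put
$$\rho_Z(v)=\max_i v(H_i).$$
As $Z$ is Galois stable, this is also well defined before $Z$ is split.

Let $C_Z\to Y$ be the pull-back of the universal stable curve, and let
$\Sigma_Z$ be the union of its sections $s_i$ and the preimage of
$\Sigma$. This is a base, toroidal over $Y$, with a birational morphism
to $Y\times\bP^1$. Over $Y$ it is embedded in a product of lines by
the cross ratios of $g$ with triples from $Z$ \cite{GHP}. We have
\begin{equation}\label{curve}
A_{C_Z,\Sigma_Z}=A_{Y,\Sigma}+\rho-\rho_Z .
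\end{equation}
Indeed, $\omega_{C_Z/Y}(\sum s_i)$ is generated by the forms
$d\log\frac{g-z_i}{g-z_j}$. It therefore equals $g^*\omega_{\bP^1}(H)$,
where $H$ is a Cartier divisor supported on $\Sigma_Z$ with
$$v(H)=\max_{i\ne j}v(H_i+H_j-\sigma_{ij}).$$
This is at most $\rho_Z(v)$, since
$v(\sigma_{ij})\ge\min\{v(H_i),v(H_j)\}$. Equality follows by choosing
$z_j\in\{0,1,\infty\}$ different from $g$ and $z_i$ at the center of
$v$. Note that \eqref{tor} and \eqref{curve} give $\rho\ge\rho_Z$.

\subsection{The threshold}
We attach to the model an invariant divisor and two functions:
$$N=\sum_{F\subset D}\rho(F)F,\qquad \varphi(v)=\rho(v)-v(N),\qquad
\theta_t=a-t\varphi.$$
Given a marking we also put $\psi(v)=\rho_Z(v)-v(N)$, so that
$\psi\le\varphi$. We call $Z$ {\it adapted} if $\rho(v)=\rho_Z(v)$
whenever $a(v)=0$.

\begin{lem}\label{finite}
There are a marking $Z$ and finitely many valuations $E_j$, with
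$\rho(E_j)=\rho_Z(E_j)$, such that for every $v$ there are $c_j\ge0$
with
\begin{equation}\label{fin}
\theta_t(v)\ge(1-t)\big(\rho(v)-\rho_Z(v)\big)+\sum_jc_j\theta_t(E_j)
\qquad(0\le t\le1).
\end{equation}
In particular $Z$ is adapted.
\end{lem}

\begin{proof}
Apply (Q5) to each component of $X$ over $Y\times\bP^1$, obtaining
$W_1\to(C_1,\Sigma_1)$. Embed $C_1$ in a projective space so that
$\Sigma_1$ and the exceptional locus over $Y\times\bP^1$ lie in the
union of the coordinate hyperplanes, while $C_1$ does not. The ratios
of the coordinates belong to $L(g)$. Let $Z$ contain their zeros and
poles, for all components of $X$. Pass to a base $(Y',\Sigma')$ over
which $Z$ splits and the leading coefficients of these ratios are
units outside $\Sigma'$.

The ratios are now units on $C_Z\setminus\Sigma_Z$, so a toroidal
modification of $C_Z$ maps to $C_1$. Pulling back $W_1$ and resolving
gives an snc pair $(W,D_W)$, toroidal over $C_Z$, which is generically
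finite over $X$ and \'etale over it outside $D_W$. We may assume that
$D_W$ contains the preimage of $D$. Let $E_j$ be its components. Extend
$v$ to $W$ and put $c_j=v(E_j)$.

As in \eqref{split}, $a(v)=A_{W,D_W}(v)-A_{Y',\Sigma'}(v)+v(R)$ with $R$
supported on $D_W$. By \eqref{tor} and \eqref{curve},
$$A_{W,D_W}-A_{Y',\Sigma'}\ge\rho-\rho_Z\ge0,$$
and all these terms vanish on the $E_j$. Hence
$a(v)\ge\rho(v)-\rho_Z(v)+\sum c_ja(E_j)$. Also
$\psi(v)=v(H-N)=\sum c_j\varphi(E_j)$. These two relations give
\eqref{fin}.
\end{proof}

Let $Z$ be split and adapted, and let $N_i$ be the part of $H_i$
supported on $D$. Then $N$ is the coefficientwise maximum of the $N_i$.
We call the model {\it ordered} if, near each point, any two of the
divisors $N_i,\sigma_{jk}$ are comparable. Put $B_i=H_i-N$, so that
$\psi(v)=\max_iv(B_i)$.

\begin{lem}\label{order}
A crepant tower makes the model ordered. Near any point $x$ of an
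ordered model, each $B_i$ is $\ge0$ or $\le0$, and at least one is
$\ge0$. Where $B_i\ge0$, it is the part of $H_i$ outside $D$. In
particular $\psi\ge0$.
\end{lem}

\begin{proof}
Apply Corollary \ref{sepcor}(2) to the blowups of the pairwise
intersections of the divisors $H_i,\sigma_{jk}$. These divisors become
comparable at the generic point of each lc center. By (Q3), the
components of $D$ through a given point contain a common lc center.
So the model is ordered.

Near $x$ we then have $N=N_l$ for some $l$, and $B_l\ge0$. Let $i\ne l$.
If $\sigma_{il}\ge N$, then $g-z_i=(g-z_l)+(z_l-z_i)$ gives $H_i\ge N$.
Otherwise $\sigma_{il}\le N$ and $\sigma_{il}\ne N$ near $x$. Then
$(g-z_l)/(z_l-z_i)$ is regular and vanishes at $x$, so
$H_i=\sigma_{il}\le N$. Finally, $B_i\ge0$ forces $N_i=N$.
\end{proof}

\begin{lem}\label{inv}
Let $t>0$, and suppose that $v(\fa)\le t\varphi(v)\le a(v)$ for all $v$.
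Then a move for $(X,D,\fa)$ leaves $\theta_t$ unchanged, and
$\varphi'\ge0$. If $\fa$ is trivial, then $a'=a$ and $\varphi'=\varphi$.
\end{lem}

\begin{proof}
The difference $\theta'_t-\theta_t$ is given by a $\bQ$-Cartier divisor
supported on $D'$. A component $F$ of $D'$ has $\theta'_t(F)=0$. It is
a relative lc place, so $0=a(F)-\ord_F(\fa)\ge\theta_t(F)\ge0$. Hence
$\theta'_t=\theta_t$. It follows that
$t\varphi'(v)=t\varphi(v)-v(\fa)+v(\fa')$, which gives the rest.
\end{proof}

\subsection{Adding one function}

\begin{thm}\label{add}
After towers and base changes, there is a split marking $Z$ such that
$(X,D)$ is a model over $(C_Z,\Sigma_Z)$ and is lc over it.
\end{thm}

\begin{proof}
Moves are taken for trivial $\fa$ unless we say otherwise.

\smallskip\noindent{\bf Step 1.} {\it We arrange that $\varphi\ge0$ and
$\theta_t\ge0$ for some $t>0$.}
Split an adapted marking by a move. Apply Proposition \ref{rel} to
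$\fb=\cO(-\sum H_i)$, and make the model ordered. By Lemma \ref{order},
$\varphi\ge\psi\ge0$. If $a(v)=0$, then
$\varphi(v)=\max_iv(B_i)\le v(\fb')=0$. Lemma \ref{finite}, applied to
the new model, now shows that $\theta_t\ge0$ for small $t$.

From now on $t$ is the largest number in $(0,1]$ with $\theta_t\ge0$.
It is rational by \eqref{fin}. Fix $Z$ as in Lemma \ref{finite}, split
it, and make the model ordered. By Lemma \ref{inv} this preserves $a$
and $\varphi$. We have $a\ge t\varphi\ge t\psi\ge0$. Call $v$
{\it active} if
$$a(v)=t\psi(v)>0.$$
Equivalently, $\theta_t(v)=0$, $\rho(v)=\rho_Z(v)$ and $a(v)>0$. Put
$$S(v)=\{i: v(H_i)=\rho_Z(v)\}.$$

\smallskip\noindent{\bf Step 2.} {\it If $t<1$, then $t$ lies in an ACC
set depending only on $n$.}
By \eqref{fin} and the maximality of $t$, some $v=E_j$ is active. After
a move we may assume that $A_{Y,\Sigma}(v)=0$ and that the model is
ordered. Let $i\in S(v)$. Near the center of $v$, the divisor $B_i$ is
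effective, integral and $\bQ$-Cartier. There $(X,D+tB_i)$ is lc, and
$v$ is an lc place with $v(B_i)>0$. So $t=\lct(X,D;B_i)$ on an open
set, and (Q2) applies.

\smallskip\noindent{\bf Step 3.} {\it We remove all active valuations,
keeping $\theta_t$ fixed, $\varphi\ge0$, and $Z$ adapted.}
Let $m$ be the maximum of $|S(v)|$ over the active $v$. For a set $S$
of $m$ indices, let $T_S\subset X$ be the union of the closed centers
of the active $v$ with $S(v)=S$.

\smallskip\noindent{\bf Claim 1.} {\it Each $T_S$ is closed. There is
an integer $e>0$ such that $\psi(v)\le e\,v(\cI_{T_S})$ for all active
$v$ with $S(v)=S$.}

Take a log resolution $(W,D_W)$ of $D$ and the $H_i$, toroidal over a
modification of $Y$, on which the $H_i$ are locally comparable. Write
$D_W=\sum F_j$ and $c_j=v(F_j)$. As in \eqref{split},
$$(a-t\psi)(v)\ge\sum c_j(a-t\psi)(F_j).$$
The nonnegative functions $\psi(v)$ and $\rho_Z(v)-v(H_i)$ are linear
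in the $c_j$. So if $v$ is active with $S(v)=S$, every $F_j$ with
$c_j\psi(F_j)>0$ is active and has $S(F_j)\supset S$. Hence
$S(F_j)=S$. Thus $T_S$ is a union of images of divisors $F_j$, and any
integer $e\ge\max\psi(F_j)$ works.

\smallskip\noindent{\bf Claim 2.} {\it The sets $T_S$ are pairwise
disjoint.}

Suppose that $x$ lies on the centers of active $v$ and $v'$, where
$S=S(v)$ and $S(v')$ are distinct sets of size $m$. Choose $i\in S$
and $j\in S(v')\setminus S$, and work near $x$. By Lemma \ref{order},
$B_i$ and $B_j$ are effective and pass through $x$. Hence
$\sigma_{ij}-N\ge0$. This divisor passes through $x$, for otherwise
$$\frac{g-z_i}{z_j-z_i}\qquad\text{and}\qquad\frac{g-z_j}{z_j-z_i}$$
would both vanish at $x$, although they differ by $1$. For
$k\in S\setminus\{i\}$ we have
$v(\sigma_{ik})\ge v(H_i)>v(H_j)=v(\sigma_{ij})$. As the model is
ordered, $\sigma_{ik}\ge\sigma_{ij}$.

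By Lemma \ref{inv}, a move pulls back all these divisors and preserves
the set of active valuations. So, to reach a contradiction, we may
assume that $A_{Y,\Sigma}(v)=0$, replacing $x$ by a point above it on
the center of $v$. Then $(X,D+tB_i)$ is lc near $x$ and has $v$ as an
lc place.

Let $F\subset D$ be a component of $\sigma_{ij}-N$ through $x$. It is
not a component of $B_i$. For $\epsilon>0$, the pair
$(X,D+(t+\epsilon)B_i)$ is not lc at $x\in F$. By inversion of
adjunction (Q3), on a log resolution the strict transform of $F$ meets
a divisor $E$ which is an lc place of $(X,D+tB_i)$ with
$\ord_E(B_i)>0$. Let $w$ be a monomial valuation at this intersection,
with weight $1$ on $E$ and a large weight on $F$. Then
$$t\,w(B_i)=A_{X,D}(w)\ge a(w)\ge t\psi(w)\ge t\,w(B_i)>0.$$
So $w$ is active and $i\in S(w)$. Moreover $w(\sigma_{ij}-N)>w(B_i)$,
which gives $w(\sigma_{ik})\ge w(\sigma_{ij})>w(H_i)$. Hence
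$w(H_k)=w(H_j)=w(H_i)$, and $S(w)\supset S\cup\{j\}$. This contradicts
the choice of $m$ and proves the claim.

\smallskip
The divisors $B_i$ with $i\in S$ are effective near $T_S$. Choose $q$
with $qN$ Cartier. By Claim 2 there is an invariant $\bQ$-ideal $\fa$,
trivial outside $\bigcup T_S$, given near $T_S$ by
$$\fa=\Big(\sum_{i\in S}\cO(-qB_i)+\cI_{T_S}^{\,qe}\Big)^{t/q}.$$
We have $v(\fa)\le t\psi(v)$ for all $v$. By Claim 1, equality holds
for active $v$ with $|S(v)|=m$. So $(X,D,\fa)$ is lc over $Y$, and
these $v$ are relative lc places.

Apply Proposition \ref{rel} to $(X,D,\fa)$ with $\fb=\fa$. By Lemma
\ref{inv}, $\theta_t$ is unchanged and $\varphi'\ge0$. Recall that
$$a'(v)=a(v)-v(\fa)+v(\fa')\le a(v).$$
If $a'(v)=0$, then $a(v)=v(\fa)\le t\psi(v)\le t\varphi(v)\le a(v)$, so
$Z$ is still adapted. No valuation becomes active. The active ones with
$|S(v)|=m$ now have $a'(v)=0$, so they cease to be active. Make the
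model ordered again. Since $m$ has dropped, finitely many repetitions
complete Step 3.

\smallskip\noindent{\bf Step 4.} {\it Conclusion.}

\smallskip\noindent{\bf Case 1.} $t<1$.
By \eqref{fin} for the model on which $Z$ was chosen, $\theta_t(v)=0$
implies $\rho(v)=\rho_Z(v)$. As no valuation is active, it also implies
$\varphi(v)=0$. Lemma \ref{finite} for the present model shows that
$\theta_{t+\epsilon}\ge0$ for small $\epsilon>0$. So the threshold has
increased, and we repeat the argument with a new marking. By Step 2
this case occurs only finitely often.

\smallskip\noindent{\bf Case 2.} $t=1$.
A component $F$ of $H_i$ outside $D$ would have
$1\ge a(F)\ge\psi(F)\ge1$, and would be active. So all $H_i$ are
supported on $D$, and $\psi=0$ by Lemma \ref{order}. By Corollary
\ref{sepcor}(3), a crepant tower makes the cross ratios morphisms. Then
$(X,D)$ is a model over $C_Z$. Finally $a\ge\varphi=\rho-\rho_Z$, which
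by \eqref{curve} says that $A_{X,D}\ge A_{C_Z,\Sigma_Z}$.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{lc}]
Let $K$ be the common function field and $y_1,\dots,y_n$ a
transcendence basis. Start from the disjoint union of the given pairs,
with trivial group.

\smallskip\noindent{\bf Step 1.} {\it Reduction to toroidal pairs.}
By Corollary \ref{raise} we reach a model $(X,D)$ such that $D$ contains
the strict transforms of the given boundaries and the divisors of the
$y_k$. By Corollary \ref{sepcor}(3) we may assume that the $y_k$ are
morphisms. This model is lc over a point. Apply Theorem \ref{add} to
$g=y_1,\dots,y_n$ in turn, and resolve the base by (B2). We obtain a
model $(X,D)$ which is lc over an $n$-dimensional snc base
$(Y,\Sigma)$, with $\bC(Y)^G=\bC(y_1,\dots,y_n)$.

Write $K_X+D=f^*(K_Y+\Sigma)+R$. As $f^{-1}(\Sigma)\subset D$, the
logarithmic ramification formula gives $R\ge0$. But $a(v)=-v(R)$, so
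$R=0$. Hence the components of $D$ restrict to toroidal valuations of
$Y$, and no divisor outside $D$ is contracted or ramified.

Let $V$ be the normalization of $Y$ in $K\otimes_{\bC(Y)^G}\bC(Y)$, and
let $X^\alpha\subset X$ be the part lying over the $\alpha$-th given
pair. There are equivariant birational morphisms $X^\alpha\to V$. By
purity, $V\to Y$ is \'etale outside $\Sigma$. By Abhyankar's lemma, $V$
is toroidal with quotient singularities. In particular $V$ is
$\bQ$-factorial, so $X^\alpha\to V$ has a relatively ample exceptional
divisor. Its components are toroidal valuations, so $X^\alpha$ is the
normalized blowup of a monomial ideal. The same argument applies after
any crepant tower.

\smallskip\noindent{\bf Step 2.} {\it A common toroidal model.}
Take an equivariant projective toroidal resolution $V'\to V$ with dual
complex $\cK$. After barycentric subdivisions, $\cK$ and $\cK/G$ are
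simplicial complexes, and each simplex of $\cK$ maps isomorphically
onto a simplex of $\cK/G$. By Corollary \ref{sepcor}(2), we may assume
that the complex of each $X^\alpha$ subdivides $\cK$. The rays of any
of its cones lie in distinct orbits, and invariant divisors are
$\bQ$-Cartier. So these cones are simplicial, and the $X^\alpha$ define
rational triangulations of $\cK/G$.

By \cite[Theorem 1.1]{AP}, two rational triangulations of a geometric
complex have a common rational iterated stellar subdivision. By
induction, so do finitely many. Further stellar subdivisions make all
cones regular. A stellar subdivision of the quotient complex extracts
one orbit of lc places and gives a variety with quotient
singularities, so it is a step of a tower. Thus the $X^\alpha$ have a
common tower $(\widehat X,\widehat D)$ which is an snc pair and in which
distinct conjugate components of $\widehat D$ are disjoint.

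\smallskip\noindent{\bf Step 3.} {\it Removing the group.}
The stabilizer of a point preserves each component of $\widehat D$
through it. An element acting trivially on their normal lines has
fixed points outside $\widehat D$, and so is trivial. Hence the
stabilizers are abelian.

By \cite[Theorem 1.2]{Be}, the smooth stack $[\widehat X/G]$, with its
snc divisor, can be transformed into one whose coarse space is smooth
with snc boundary. The steps are root constructions along boundary
components, and blowups of smooth centers having normal crossings with
the boundary, whose exceptional divisors are added to the boundary. A
root construction does not change the coarse space. The blowup of an
irreducible center induces an isomorphism or a divisorial contraction
of coarse spaces. These spaces are locally finite quotients of snc
pairs, so they are $\bQ$-factorial and klt, with lc boundary. The last
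coarse space is the required $W$.

At every stage, the boundary on the quotient was lc and at least the
sum of the strict transform of $\Delta$ and the reduced exceptional
divisor. This proves (1) and (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the sequence of Theorem \ref{lc}. Let $E_i$ be the exceptional
divisor of $\pi_i:X_i\to X_{i-1}$. Inductively, let $\Delta_i$ be the
strict transform of $\Delta_{i-1}$ plus $(1-\delta_i)E_i$, where
$\delta_i$ is rational and
$$0<\delta_i<\min\{1,A_{X_{i-1},\Delta_{i-1}}(E_i)\}.$$
The pair $(X_i,\Delta_i)$ is klt. Indeed, a valuation centered in the
exceptional locus of $X_i\to X$ has log discrepancy at least
$\sum_{j\le i}\delta_jv(E_j)>0$ by Theorem \ref{lc}(2), and any other
valuation has the same log discrepancy as for $(X,\Delta)$. Finally,
$K_{X_i}+\Delta_i-\pi_i^*(K_{X_{i-1}}+\Delta_{i-1})$ is a positive
multiple of $E_i$, and $-E_i$ is $\pi_i$-ample.
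\end{proof}

\section{Further remarks}

A boundary on $W$ is needed in Theorem \ref{main}, since the ordinary
minimal model program of a smooth variety produces only terminal
varieties. For terminal $X$ one may hope to do without it, as in
dimension three \cite{Ch}. Our proof does not give this. It uses that
every exceptional divisor can be put into an lc boundary with
coefficient one, and its extractions need not preserve terminality.

\begin{prbm}
Is every $\bQ$-factorial terminal projective variety obtained from a
smooth one by $K$-negative divisorial contractions?
\end{prbm}

Our resolution also modifies the smooth locus, because it makes the
auxiliary functions $y_1,\dots,y_n$ regular and toroidal.

\begin{prbm}
For a single klt variety $X$, can the resolution of Theorem \ref{main}
be chosen to be an isomorphism over the smooth locus of $X$?
\end{prbm}

\end{document}
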